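\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\DD}{\mathbf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\Uo}{\mathrm U(1)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ph}{ph}

\title{Nontrivial symmetry protected topological phases of spin and Fermion systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study SPT phases on $\Z^d$ for arbitrary $d$. We prove that different cohomology classes of an elementary abelian $2$-group, with or without time reversal, give different phases. We also determine, in every dimension, exactly how many copies of a lattice Dirac fermion are made trivial by symmetric interactions.
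\end{abstract}

\section{Introduction}

Symmetry protected topological (SPT) phases go back to Gu and Wen \cite{GW}. A gapped ground state lies in a nontrivial SPT phase if it can be deformed to a product state, but only along paths that break a given symmetry. In one and two dimensions there are rigorous indices that detect this. For Fermion systems they were derived by Bourne and Ogata \cite{BO} and by Ogata \cite{O2}; for two-dimensional spin systems see \cite{O1,S1,BDDC}. In higher dimensions there are invariants for connected Lie groups \cite{KS} and spectra of invertible phases \cite{Kub,JST}. For finite symmetry groups, however, we know of no published proof that the standard models in dimension $d\ge3$ are nontrivial.

Two predictions about these models are basic to the subject. The first is that group cohomology distinguishes the states constructed in \cite{CGLW}. The second is that interactions reduce the integer classification of free fermions to a finite cyclic group. This reduction was discovered for $d=1$ by Fidkowski and Kitaev \cite{FK}. The order $16$ for $d=3$, and the growth of the order with $d$, were obtained by physical arguments \cite{FCV,WS,Kit,MFM,QKS}. The orders have also been computed under the assumption that lattice phases are described by invertible field theories \cite{KTTW,FH,DKS}. In this paper we prove the first prediction for elementary abelian $2$-groups and the second for lattice Dirac fermions, in every dimension.

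We now fix the setting; further notation is in Appendix \ref{appA}. A \emph{system} on $\Z^d$, $d\ge1$, assigns to each site the algebra $\A_x=\mathrm{End}(V_x)$ of a $\Z_2$-graded Hilbert space, with $\sup_x\dim V_x<\infty$. All tensor products are graded, $\A_X=\bigotimes_{x\in X}\A_x$, and $\Theta$ is the grading automorphism. All states are even. A \emph{spin system} is one with trivial grading.

The symmetry is a compact group $\G$ with a homomorphism $s:\G\to\Z_2$. It acts on each $\A_x$ by even $*$-automorphisms, and $g$ is antilinear exactly when $s(g)=1$. In the Fermionic case a fixed central element of $\G$ acts as $\Theta$. A state $\omega$ is \emph{invariant} if $\omega\circ g$ equals $\omega$ for $s(g)=0$ and $\bar\omega$ for $s(g)=1$.

An \emph{interaction} is a family of even self-adjoint elements $\Psi(Y,t)\in\A_Y$, for $Y$ finite, piecewise continuous in $t\in[0,1]$, with
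\begin{equation}\label{decay}
\sup_x\sum_{Y\ni x}(1+\operatorname{diam}Y)^k\sup_t\|\Psi(Y,t)\|<\infty\qquad\text{for all }k .
\end{equation}
Its time-one evolution is called a \emph{locally generated automorphism}. We call it \emph{symmetric} if $g(\Psi(Y,t))=(-1)^{s(g)}\Psi(Y,t)$ for all $g$.

\begin{defn}
Two invariant pure states are \emph{in the same phase}, written $\omega_1\sim\omega_2$, if
\[
\omega_1\otimes\varphi_1=(\omega_2\otimes\varphi_2)\circ\alpha
\]
after an equivariant on-site identification of the two systems. Here $\varphi_1,\varphi_2$ are invariant pure product states and $\alpha$ is a symmetric locally generated automorphism. A state is \emph{trivial} if it is in the phase of an invariant product state. For spin systems the ancillas $\varphi_i$ are spin systems as well.
\end{defn}

This is an equivalence relation compatible with stacking. A symmetric gapped path of the kind considered in \cite{O2} produces such an $\alpha$ through the spectral flow \cite{MO,NSY}. Our nontriviality statements therefore exclude those paths.

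\section{Main result}\label{main}

We first describe the spin models. Let $G=\Z_2^k$, written additively, with any homomorphism $s:G\to\Z_2$. Let $\nu:G^{d+2}\to\F_2$ be a normalized homogeneous $(d+1)$-cocycle. Thus $\nu$ is invariant under simultaneous translation, has zero coboundary, and vanishes when two consecutive arguments agree.

Let $K$ be the barycentric subdivision of a cubical lattice, scaled so that its vertex set is $R\Z^d$ for some integer $R\ge1$. The \emph{colour} of a vertex is the dimension of the cell of which it is the centre. Each $d$-simplex $\Delta=(v_0,\dots,v_d)$ is ordered by colour. Put a spin $b_v\in G$ at each vertex. An element $g$ acts by $b_v\mapsto b_v+g$, followed by complex conjugation if $s(g)=1$. The \emph{group cohomology state} $\omega_\nu$ has wave function
\begin{equation}\label{F}
(-1)^{F_\nu(b)},\qquad F_\nu(b)=\sum_\Delta\nu(0,b_{v_0},\dots,b_{v_d}).
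\end{equation}
That is, $\omega_\nu$ is obtained from the uniform superposition $|+\rangle$ by the finite-range diagonal automorphism $u_\nu=\mathrm{Ad}(-1)^{F_\nu}$. The cocycle condition makes $u_\nu$ commute with $G$.

We write $H^{d+1}(G,\Uo_s)$ for cohomology in which $g$ conjugates the coefficients when $s(g)=1$. This group has exponent $2$, so each of its classes is of the form $[(-1)^\nu]$.

\begin{thm}\label{thmspin}
Let $d\ge1$ and $G=\Z_2^k$. If $\omega_\nu\sim\omega_{\nu'}$ as states of spin systems, then $[(-1)^\nu]=[(-1)^{\nu'}]$ in $H^{d+1}(G,\Uo_s)$.
\end{thm}

\begin{cor}\label{corspin}
Let $\G$ be any finite group. If a class in $H^{d+1}(\G,\Uo_s)$ has nonzero restriction to an elementary abelian $2$-subgroup, then the associated state of \cite{CGLW} is nontrivial.
\end{cor}

Next we describe the Fermion models. A \emph{Dirac module} is a real Euclidean space $W$ with anticommuting self-adjoint involutions $\Gamma_0,\dots,\Gamma_d$ on $W_\C$, where $\Gamma_0$ is imaginary and the others are real. Put
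\[
t=i\Gamma_0\Gamma_1\cdots\Gamma_d,\qquad t^2=(-1)^{(d+2)(d+3)/2}.
\]
The matrix $t$ is real orthogonal. We require $\tr t=0$, which is automatic unless $d\equiv2\bmod4$. In that case it excludes chiral superconductors.

Consider the self-dual CAR algebra generated by $B(f)$, $f\in\ell^2(\Z^d)\otimes W_\C$. The \emph{Dirac state} $\omega_W$ is the quasi-free ground state of
\[
H_W(k)=\sum_{a=1}^d\sin k_a\,\Gamma_a+\Big(d-1-\sum_{a=1}^d\cos k_a\Big)\Gamma_0 .
\]
The group $\G$ is generated by $\Theta$ and
\[
g(B(f))=B(tf)\quad(d\text{ even, linear}),\qquad g(B(f))=B(t\bar f)\quad(d\text{ odd, antilinear}).
\]
For odd $d$ we also allow $W$ to be a vector space over $\F=\C$ or $\mathbb H$, with $\F$-linear $\Gamma_a$. The unit scalars $\Uo$ or $\mathrm{SU}(2)$ are then added to $\G$. Otherwise we put $\F=\R$.

\begin{thm}\label{thmdirac}
For every $d\ge1$ and each of these symmetry groups,
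\[
\omega_W\sim\omega_{W'}\quad\Longleftrightarrow\quad\dim_\R W\equiv\dim_\R W'\pmod{2^{d+3}} .
\]
In particular, $\omega_W$ is trivial if and only if $2^{d+3}$ divides $\dim_\R W$.
\end{thm}

The minimal Dirac state thus has the following order.
\[
\begin{array}{l|ccccccccc}
d&1&2&3&4&5&6&7&8&9\\\hline
\F=\R&8&8&16&16&16&16&32&64&128\\
\F=\C&4&&8&&16&&32&&64\\
\F=\mathbb H&2&&4&&16&&32&&32
\end{array}
\]
For odd $d$ these are all the integer entries of the periodic table in the five chiral classes. The first row is BDI for $d\equiv1$ and DIII for $d\equiv3\bmod4$. The second is AIII, and the third is CII and CI respectively. For even $d$ the symmetry is unitary, with $g^2=1$ for $d\equiv2$ and $g^2=\Theta$ for $d\equiv0\bmod4$. The entry $16$ at $d=4$ is the lattice counterpart of the $\Z_{16}$ anomaly of Weyl fermions with $\Z_4$ symmetry \cite{GM}.

We do not claim that these states exhaust all phases, and we do not treat cohomology classes of odd order. The equivalences in Theorem \ref{thmdirac} are implemented by interactions with exponential tails.

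The proof realizes on the lattice the partition function on a manifold $M$, such as $\R P^{d+1}$, which field theory predicts to be an invariant \cite{KTTW,FH,SSR}. We build states on $M$ by reflecting a polytope in its facets, each reflection being a canonical purification \cite{Wor}. Sopenko used canonical purifications to define an index in two dimensions \cite{S2}. He also pointed out the main obstacle: the purification of half of a short-range entangled state can have long-range correlations. Our key step removes this obstacle in all dimensions. We show that if the cut is a random Lipschitz surface, the marginal is a quantum Markov network up to errors smaller than any power. The reduction of Dirac states to spin models in Section \ref{dirac} makes rigorous the idea of fluctuating mass terms of \cite{Kit,MFM}.

Section \ref{auto} collects facts on symmetric evolutions. Section \ref{markov} proves the Markov property and its consequences. Section \ref{hol} defines a holonomy associated with $M$ and evaluates it on $\omega_\nu$. Section \ref{stab} shows that the holonomy of a trivial state is $1$ and proves Theorem \ref{thmspin}. Section \ref{dirac} proves Theorem \ref{thmdirac}.

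\section{Automorphic equivalence}\label{auto}

Much of the argument takes place in a box of side $O(L)$ with $L\to\infty$. The Hilbert space dimension at each lattice point stays bounded. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$, and $\approx$ denotes equality up to a negligible error. Such estimates are always uniform over the families considered, so polynomially many errors can be added.

\begin{defn}
Let $\xi=L^\epsilon$ with $\epsilon>0$ fixed. A pure state $\psi$ is \emph{$\xi$-local} if $\psi\approx U\Omega$, where $\Omega$ is a product of homogeneous vectors and $U$ is an even unitary such that $U\A_xU^*$ and $U^*\A_xU$ lie in $\A_{x^{+\xi}}$ for all $x$. No symmetry is required.
\end{defn}

We use the following standard facts. Parts (ii) and (iii) follow from Lieb--Robinson bounds \cite{NSY}, and part (i) is the block decomposition of \cite{HHKL} applied with those bounds.

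\begin{lem}\label{LR}
Let $\Psi$ generate $\alpha$, and let $\psi$ be obtained from a pure product state $\Omega$ by the restriction of $\Psi$ to the box. The following hold for every $\epsilon>0$, with errors depending only on the bounds \eqref{decay}.
\begin{enumerate}
\item[(i)] $\psi$ is $\xi$-local.
\item[(ii)] Multiplying terms of $\Psi$ that contain a site $z$ by numbers in $[0,1]$ changes the marginal of $\psi$ outside $z^{+\xi}$ negligibly.
\item[(iii)] The marginals of $\psi$ and $\Omega\circ\alpha$ on the sites at distance at least $\xi$ from the boundary differ negligibly.
\end{enumerate}
\end{lem}

\begin{lem}\label{prod}
Let $\G$ be finite and let $\Omega,\Omega'$ be invariant pure product states of one system. Then $\Omega'\otimes\varphi=(\Omega\otimes\varphi)\circ\alpha$ for an invariant pure product state $\varphi$ and a symmetric locally generated $\alpha$.
\end{lem}

\begin{proof}
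Implement $\G$ on $V_x$ so that $\Omega_x$ is fixed. Then $\Omega'_x$ has a charge $c_x$ in the finite group $Q=H^1(\G,\Uo_s)$, and charges add under tensor products. Two vectors of equal charge are joined by a symmetric rotation: after adjusting phases, they transform by the same cocycle and have real inner product.

Give each site two ancillas, each containing one vector of every charge and starting in charge $0$. Let $x'$ be the next site after $x$ in the first direction, and choose $q_x\in Q$ with $q_{x'}-q_x=c_x$. Rotate the second ancilla at $x$ and the first at $x'$ into the charges $-q_{x'}$ and $q_{x'}$. Starting from $\Omega'$, every site now has total charge $0$ and can be rotated to $\Omega_x\otimes\varphi_x$.
\end{proof}

We need a second form of $\omega_\nu$. For each simplex $\Delta$, place a register $\C|\emptyset\rangle\oplus\ell^2(G^{d+1})$ at its first vertex, with $|\emptyset\rangle$ invariant. Let $\tilde\omega_\nu$ be the state
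\begin{equation}\label{ghz}
\sum_b(-1)^{F_\nu(b)}\bigotimes_\Delta|b_{v_0},\dots,b_{v_d}\rangle .
\end{equation}
It is an on-site diagonal unitary applied to a product of GHZ states, one for each vertex.

\begin{lem}\label{stack}
We have $\omega_\nu\otimes\omega_{\nu'}\sim\omega_{\nu+\nu'}$. Moreover, a symmetric evolution takes $\omega_\nu\otimes|\emptyset\rangle$ to $|+\rangle\otimes\tilde\omega_\nu$.
\end{lem}

\begin{proof}
The real rotation of one spin from $|+\rangle$ to $|b\rangle$, controlled by another spin with value $b$, is symmetric. Apply it to the two spins at each vertex, conjugated by $u_\nu\otimes u_{\nu'}$. This takes $\omega_\nu\otimes\omega_{\nu'}$ to $\sum_b(-1)^{F_\nu(b)+F_{\nu'}(b)}|b,b\rangle$. The inverse rotation, now without conjugation, decouples the second spin.

For the second claim, rotate each register from $|\emptyset\rangle$ to $|b_{v_0},\dots,b_{v_d}\rangle$, controlled by the spins. Then rotate each spin to $|+\rangle$, controlled by one of its copies.
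\end{proof}

For two configurations $\beta,b$ define the prism expression
\[
\nu_\Delta(\beta,b)=\sum_{k=0}^d\nu(\beta_{v_0},\dots,\beta_{v_k},b_{v_k},\dots,b_{v_d}).
\]
By normalization, $F_\nu(b)=\sum_\Delta\nu_\Delta(0,b)$. If $\beta$ and $\beta'$ differ at one vertex $v$ only, then
\begin{equation}\label{prism}
\sum_{\Delta\ni v}\big(\nu_\Delta(\beta,b)+\nu_\Delta(\beta',b)\big)=\sum_{\Delta\ni v}\nu_\Delta(\beta,\beta').
\end{equation}
To see this, evaluate $\nu$ on the boundary of the product of $\Delta$ with a triangle labelled $(\beta,\beta',b)$. The three prism terms of $\Delta$ add up to a sum of terms indexed by the facets of $\Delta$. A facet containing $v$ occurs twice in \eqref{prism}. On any other facet $\beta=\beta'$, so its term vanishes by normalization.

\section{Markov property of short-range entangled states}\label{markov}

In this section the box lies in $\Z^n$ and there is no symmetry. For a state $\psi$, a set of sites $X$ and a set $S\subset\R^n$, put
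\[
\I(X,S,r)=I\big(X\setminus S^{+r}:X\cap S\ \big|\ X\cap S^{+r}\setminus S\big).
\]
By the chain rule this is decreasing in $r$. It need not be small for a given $X$, even for finite-depth circuit states \cite{S2}.

Put $N=\lceil\xi\rceil$ and $\ell=20nN\xi$. Let $f_i$, for \emph{nodes} $i\in\ell\Z^n$, be the multilinear hat functions. They sum to $1$, and $f_i$ is supported in $i^{+\ell}$. For integers $h_i\in[-N,N]$ the function $h(x)=10\xi\sum_ih_if_i(x)$ is $1$-Lipschitz. Given a $1$-Lipschitz function $\phi$, let
\[
X(h)=\{x:\phi(x)\le h(x)\}.
\]

\begin{prop}\label{generic}
Let $\psi$ be $\xi$-local and let the $h_i$ be independent and uniform on $\{1,\dots,N\}$. Then $\mathbb E\,\I(X(h),S,\xi^3)$ is negligible, uniformly in $\phi$ and $S$.
\end{prop}

By continuity of the entropy we may assume that $\psi=U\Omega$ exactly. Write $h-1_i$ for the result of lowering $h_i$ by one, and define the cost of this move by
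\[
m_r(h,i)=I\big(X(h)\setminus i^{+r}:X(h)\setminus X(h-1_i)\ \big|\ X(h-1_i)\cap i^{+r}\big).
\]
The next lemma bounds $\I$ by the cost of digging a shallow trench around $S$. Its proof uses the dressed swaps familiar from \cite{ANW}.

\begin{lem}\label{trench}
Let $r\ge20\ell$ and suppose all $h_i>-N$. Let $i_1,\dots,i_p$ be the nodes with $|\dist(i,S)-2r|\le2\ell$, and put $h^k=h-1_{i_1}-\dots-1_{i_k}$. Then
\[
\I(X(h),S,4r)\le\sum_{k=1}^pm_r(h^{k-1},i_k).
\]
\end{lem}

\begin{proof}
Let $A=X(h)\setminus S^{+4r}$, let $C=X(h)\cap S$, and let $B$ be the rest of $X(h)$. Then $X(h^p)=AB'C$ with $B'\subset B$. We claim that
\begin{equation}\label{dp}
I(A:B'C)\le I(A:B).
\end{equation}
Take two copies of the system in the state $\psi\otimes\psi$, and put
\[
T=(U\otimes U)\,\mathrm{Swap}_{S^{+2r}}\,(U\otimes U)^* ,
\]
where the copies are exchanged on $S^{+2r}$. This unitary preserves $\psi\otimes\psi$. Consider $T^*\A_xT$ for a site $x$ of the first copy. If $\dist(x,S)\le2r-\xi$, it is the algebra of $x$ in the second copy. If $\dist(x,S)>2r+\xi$, then $T$ commutes with $\A_x$. In the remaining case it is supported in $x^{+2\xi}$ in the two copies.

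In that last case $h^p(x)=h(x)-10\xi$. Since $\phi-h$ is $2$-Lipschitz, $x\in X(h^p)$ then implies that all sites of $x^{+2\xi}$ lie in $B$. So $T$ commutes with $\A_A$, and it carries $\A_{B'C}$ into the algebra generated by $\A_B$ and the second copy. The second copy is independent of the first, so monotonicity of mutual information gives \eqref{dp}.

Therefore
\[
I(A:C|B)\le I(A:BC)-I(A:B'C)=\sum_kI\big(A:X(h^{k-1})\setminus X(h^k)\ \big|\ X(h^k)\setminus A\big).
\]
The ball $i_k^{+r}$ is disjoint from $A$. Moving the sites outside that ball from the conditioning to the first argument can only increase the $k$th term, and turns it into $m_r(h^{k-1},i_k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Put $r_k=20\ell\cdot5^k$. Let $\mu_k$ be the supremum of $\mathbb E\,m_{r_k}(h,i)$ over all $\phi$, all nodes $i$, and all product distributions with two properties:
\begin{enumerate}
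\item[(a)] all heights lie in $[k+1-N,N]$;
\item[(b)] every height at a node in $i^{+r_k}$ is uniform on an interval of $N$ consecutive integers.
\end{enumerate}
Trivially $\mu_0\le CL^n$. We show that
\begin{equation}\label{rec}
\mu_{k+1}\le C_k\mu_k/N ,
\end{equation}
with $C_k$ depending only on $k$ and $n$.

Fix all heights except $h_i$. The set $A=X(h)\setminus i^{+r_{k+1}}$ does not depend on $h_i$, and
\[
m_{r_{k+1}}(h,i)=I\big(A:X(h)\setminus A\big)-I\big(A:X(h-1_i)\setminus A\big).
\]
Summing over the $N$ values of $h_i$, the right side telescopes. Only sites in $S=i^{+\ell}$ are affected by $h_i$. So the sum is at most $\I(X(h^*),S,4r_k)$, where $h^*$ has the largest value of $h_i$.

Apply Lemma \ref{trench} with $r=r_k$. It produces at most $C_k$ terms. For each of them the ball of radius $r_k$ about its node lies in $i^{+r_{k+1}}$ and avoids $i$. Hence, as the remaining heights vary, the lowered configuration satisfies (a) and (b) for $k$. This proves \eqref{rec}, so $\mu_k\le C'_kL^nN^{-k}$.

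For a general $S$, fix $k$. For large $L$ we have $4r_k\le\xi^3$, and Lemma \ref{trench} gives
\[
\mathbb E\,\I(X(h),S,\xi^3)\le CL^n\mu_k\le C''_kL^{2n-k\epsilon}.
\]
Since $k$ is arbitrary, this is negligible.
\end{proof}

Let $D_X\psi$ be the canonical purification of the marginal $\psi_X$ (Appendix \ref{appB}). We regard it as a state on $X$ with two copies of each site.

\begin{prop}\label{double}
Let $\mathcal F$ be a set of polynomially many $\xi$-local states and let $\phi$ be $1$-Lipschitz. There is a set of sites $X$ with $\{\phi\le0\}\subset X\subset\{\phi\le\xi^3\}$ such that for every $\psi\in\mathcal F$:
\begin{enumerate}
\item[(i)] $D_X\psi$ is $\xi^4$-local;
\item[(ii)] $(D_X\psi)_O\approx(D_{X\cap O^{+\xi^3}}\psi)_O$ for every ball $O$.
\end{enumerate}
Statement (ii) also holds when $X$ is the whole box.
\end{prop}

\begin{proof}
Tile the box by cubes of side $5\xi^3$. Colour them with $2^n$ colours according to the parities of their coordinates, and list them as $Q_1,Q_2,\dots$, one colour after another. For a height function $h$ put
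\[
X_k=\big\{x:\max\big(\phi(x),\dist(x,Q_1\cup\dots\cup Q_k)\big)\le h(x)\big\},\qquad X_0=\emptyset .
\]
Each $X_k$ has the form treated in Proposition \ref{generic}, and the last one is $X=X(h)$. Moreover $X_k\setminus X_{k-1}\subset Q_k^{+\xi^3}$.

Add up the quantities $\I(X_k,Q_k^{+\xi^3},\xi^3)$ and $\I(X,O,\xi^3)$ over all $k$, all $\psi$ and all balls $O$. There are only polynomially many distinct terms, so the sum has negligible expectation. Fix $h$ for which it is at most its expectation.

Apply Lemma \ref{petz} with $C=X_k\setminus X_{k-1}$ and $B=X_{k-1}\cap Q_k^{+2\xi^3}$. By the chain rule the relevant conditional mutual information is negligible. Thus $D_{X_k}\psi$ is obtained, up to a negligible error, from $D_{X_{k-1}}\psi$ and a product state by an even unitary supported in $X\cap Q_k^{+2\xi^3}$. Unitaries of one colour have disjoint supports. So their product has range $O(\xi^3)$, which proves (i).

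For (ii), apply Lemma \ref{petz} with $A=X\cap O$ and $C=X\setminus O^{+\xi^3}$; the unitary does not act on $O$. If $X$ is the whole box, purity gives $I(A:C|B)=I(A:C)$, which is negligible for a $\xi$-local state.
\end{proof}

By (ii) and property (D1) of Appendix \ref{appB}, the marginal of $D_X\psi$ on $O$ is determined, up to negligible errors, by $X\cap O^{+\xi^3}$ and the marginal of $\psi$ on that set.

The last lemma of this section assembles local marginals into a global state. It plays the role of merging in \cite{SKK}.

\begin{lem}\label{glue}
Fix $\eta>0$, and put $\kappa=\eta/100$ and $\zeta=L^{1/4}$. Suppose that for each ball $O$ of radius at most $\eta L$ we are given a state $\sigma_O$ on $\A_O$. Assume that $\sigma_O$ is the marginal of a $\zeta$-local state of some system that has the same sites in $O$, and that $(\sigma_O)_{O'}\approx\sigma_{O'}$ for $O'\subset O$. Then there is a pure state $\hat\psi$ with the following properties.
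\begin{enumerate}
\item[(i)] $\hat\psi_O\approx\sigma_O$ for all balls of radius at most $\eta L/2$.
\item[(ii)] For every state $\rho$ and every set $S$, up to a negligible error,
\[
\|\rho_S-\hat\psi_S\|\le C\max_O\|\rho_O-\sigma_O\|^{1/2},
\]
where $O$ runs over the balls of radius $\kappa L$ that meet $S$, and $C$ is independent of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Tile the box by cubes $Q_1,\dots,Q_p$ of side $\kappa L/10$; the number $p$ is bounded. Let $O_k$ be the ball of radius $\kappa L/2$ concentric with $Q_k$, and let $U_k\Omega_k$ approximate the $\zeta$-local state belonging to it. Put $Y_k=Q_k^{+4p\zeta}$. The matrix algebra $U_k\A_{Y_k}U_k^*$ is a tensor factor of $\A_{O_k}$, and $U_k\Omega_k$ restricts to a pure state on it. Let $\Pi_k$ be the support projection of that state. Let $\mathcal R_k$ be the unital completely positive map that evaluates this tensor factor in that state. Then $\sigma_{O_k}(\Pi_k)\approx1$, and for every state $\rho$,
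\[
\|\rho\circ\mathcal R_k-\rho\|\le C\,(1-\rho(\Pi_k))^{1/2}.
\]

The map $\mathcal R_k$ conjugates by $U_k^*$, removes $Y_k$, and conjugates back. It therefore sends $\A_S$ into the algebra of $S^{+2\zeta}\setminus Q_k^{+(4p-1)\zeta}$. After the remaining maps are applied, the support still avoids $Q_k$. Hence $\mathcal R_1\circ\dots\circ\mathcal R_p$ takes scalar values and defines a state $\hat\rho$. On $\A_S$ only the maps whose cubes lie within $O(\zeta)$ of $S$ act nontrivially. Summing over these cubes,
\begin{equation}\label{res}
\|\rho_S-\hat\rho_S\|\le C\sum_k(1-\rho(\Pi_k))^{1/2}.
\end{equation}
This gives (ii) for $\hat\rho$. Taking for $\rho$ an extension of $\sigma_O$, with $O$ of radius $\eta L$, gives (i) for $\hat\rho$.

In particular $\sum_k(1-\Pi_k)$ has negligible expectation in $\hat\rho$. The same is then true in some homogeneous eigenvector $\hat\psi$ of $\hat\rho$. By \eqref{res}, $\hat\psi\approx\hat\rho$.
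\end{proof}

\section{The holonomy}\label{hol}

\subsection{An overview}

Put $n=d+1$. We restrict an invariant state in $n$ dimensions to a large polytope and double it across each facet in turn. The result is a state on a product of spheres, folded onto the polytope. Combining reflections with the on-site symmetry gives a group acting freely, and Lemma \ref{glue} produces a state on the quotient manifold $M$.

Given a $d$-dimensional state, we place it on a hyperplane and move that hyperplane through the polytope. This gives a loop of states on $M$, and we consider its Berry holonomy. We show here that passing from $\omega_0$ to $\omega_\nu$ multiplies the holonomy by $(-1)^{\langle\nu,[M]\rangle}$. In Section \ref{stab} we show that the holonomy of a trivial state is $1$. Throughout, $\G$ is finite.

\subsection{States on a quotient of a product of spheres}

Let $P\subset\R^n$ be a product of simplices of dimensions $n_1,\dots,n_q\ge1$, with $m$ facets. Write $LP=\{\phi_1,\dots,\phi_m\le0\}$, where the $\phi_i$ are affine with Lipschitz constant $1$. In each simplex factor the facet inequalities cannot all be nearly violated at once. So we can fix $\eta\in(0,1/10)$ such that, for every point $z$, the facets with $\phi_i(z)\ge-5\eta L$ have a common vertex. We use $\kappa$ and $\zeta$ as in Lemma \ref{glue}, and work in a box containing $(LP)^{+2L}$.

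The group $E=\Z_2^m$, with basis $e_1,\dots,e_m$, acts by coordinate reflections on $\mathcal Z=S^{n_1}\times\dots\times S^{n_q}$, with quotient $P$; compare \cite{DJ}. For a set $J$ of facets let $E_J$ be the span of the $e_i$, $i\in J$. A subgroup $\Lambda\subset E$ acts freely exactly when $\Lambda\cap E_J=0$ whenever the facets in $J$ have a common vertex.

Given sets of sites $X_1,\dots,X_m$, define
\[
\DD\psi=D_{X_m}\cdots D_{X_1}\psi .
\]
Its sites are pairs $(x,e)$ with $x\in X=\bigcap_iX_i$ and $e\in E$; we call $e$ the \emph{sheet}. By (D4) in Appendix \ref{appB}, the group $\G$ acts on this system, and so do antilinear maps $j_i$ that move the sheet $e$ to $e+e_i$. They satisfy
\begin{equation}\label{rel}
j_i^2=1,\qquad j_ij_k=\Theta j_kj_i\quad(i\ne k),\qquad j_ig=\Theta^{s(g)}gj_i .
\end{equation}
If $\psi$ is invariant, all these maps preserve $\DD\psi$. For $\lambda\in E$ let $j^\lambda$ be the ordered product of the $j_i$ that occur in $\lambda$, and let $|\lambda|$ be their number.

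\begin{defn}\label{structure}
A \emph{structure} consists of $P$, a subgroup $\Lambda\subset E$ acting freely on $\mathcal Z$, and elements $g_\lambda\in\G$ such that $\iota_\lambda=j^\lambda g_\lambda$ is an action of $\Lambda$ by linear automorphisms. We put $M=\mathcal Z/\Lambda$.
\end{defn}

We use two kinds of structure.
\begin{enumerate}
\item[(S)] For spin systems with $\G=G$, any homomorphism $\lambda\mapsto g_\lambda$ with $s(g_\lambda)\equiv|\lambda|\bmod2$ gives one.
\item[(F)] Let $\G=\langle g,\Theta\rangle$ be the group of a Dirac module, let $P$ be a simplex, and let $\Lambda$ be generated by the antipodal map. Then $m=d+2$ and $M=\R P^{d+1}$. Since $s(g)\equiv d\equiv m\bmod 2$, the map $\iota=j_1\cdots j_mg$ is linear. By \eqref{rel},
\[
\iota^2=\Theta^{m(m+1)/2}g^2=1 ,
\]
because $g^2=\Theta^{(d+2)(d+3)/2}$.
\end{enumerate}
The identity in (F) is the only point at which the nontriviality proof uses the value of $g^2$.

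The \emph{quotient system} has sites $(x,e+\Lambda)$, the algebras of $(x,e)$ and $(x,e+\lambda)$ being identified by $\iota_\lambda$.

Let $\xi=L^\epsilon$ with $\epsilon=4^{-m-1}$, so that $\xi^{4^m}=\zeta$. Let $\mathcal F$ be a polynomially large set of $\xi$-local states. For a set $J$ of facets, let $\DD_J\psi$ be defined like $\DD\psi$, but with $X_i$ replaced by the whole box for $i\notin J$. By (D2), $\DD_J\psi$ is a tensor product over the cosets of $E_J$. Each factor arises from $\psi$ by doublings and complex conjugations.

We choose $X_1,\dots,X_m$ in this order. The set $X_i$ is given by Proposition \ref{double} for $\phi_i$, with $\xi^{4^{i-1}}$ in place of $\xi$. It is applied to all factors produced from $\mathcal F$ in the first $i-1$ steps, for all $J$. Then every factor of every $\DD_J\psi$ is $\zeta$-local.

For a ball $O$ of radius at most $\eta L$, let $J(O)$ be the set of $i$ such that $\phi_i>-\eta L$ somewhere on $O$. These facets have a common vertex. Applying Proposition \ref{double}(ii) at each step gives, with $J=J(O)$,
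\begin{equation}\label{loc}
(\DD\psi)_O\approx(\DD_J\psi)_O .
\end{equation}
It also shows that this marginal depends, up to negligible errors, only on $\psi_{O^{+\zeta}}$.

Choose a complement $E'$ of $\Lambda$ in $E$ that contains $E_J$. Let $\sigma_O(\psi)$ be the marginal of $\DD_J\psi$ on $O\times E'$, regarded as a state of the quotient system. For invariant $\psi$ it does not depend on $E'$, because $\iota_\lambda$ permutes the factors of $\DD_J\psi$. For $O'\subset O$ the same $E'$ can be used, so by \eqref{loc} these states satisfy the hypotheses of Lemma \ref{glue}. We denote the resulting pure state by $\hat\psi$.

\begin{lem}\label{desc}
Let $\psi,\psi'\in\mathcal F$ be invariant.
\begin{enumerate}
\item[(i)] If $O$ has radius at most $\eta L/2$, then $(\DD\psi)_O\approx\bigotimes_{\lambda\in\Lambda}\iota_\lambda(\hat\psi_O)$, where $\hat\psi_O$ is placed on the sheets $E'$.
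\item[(ii)] Suppose $\psi$ and $\psi'$ agree outside $z^{+\kappa L/2}$. Then $\hat\psi$ and $\hat\psi'$ agree outside $z^{+3\kappa L}$, and so do $\DD\psi$ and $\DD\psi'$. If instead $\psi$ and $\psi'$ agree on $(LP)^{+L}$, then $\hat\psi\approx\hat\psi'$. Agreement is meant up to negligible errors.
\item[(iii)] Up to a negligible error, $\|\hat\psi-\hat\psi'\|\le C\|\psi-\psi'\|^c$, with $C,c>0$ independent of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{loc} and the product structure of $\DD_J\psi$. Part (ii) follows from the local dependence in \eqref{loc} and Lemma \ref{glue}(ii), applied on the quotient system and on the doubled system. Part (iii) follows from (D1) and Lemma \ref{glue}(ii).
\end{proof}

\subsection{Sweeping a layer through the polytope}

Let $\Omega$ be an invariant pure product state of a $d$-dimensional system. Choose the gradings and the implementers of $\G$ so that each $\Omega_x$ is even and invariant. Put a copy of the system on every horizontal layer of the box.

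Let $\psi$ be a state of one layer. We put it on the lowest layer, with $\Omega$ on all the others, and move it upwards one site at a time. To move a site we use the rotation
\[
v\otimes\Omega_x\longmapsto\cos\theta\;v\otimes\Omega_x+\sin\theta\;\Omega_x\otimes v\qquad(v\perp\Omega_x),\qquad0\le\theta\le\pi/2 ,
\]
on that site and the one above it, extended by the identity on the orthogonal complement of these planes. It is even, it is symmetric, and it fixes $\Omega_x\otimes\Omega_x$. A layer is completed before the next one is started. Each rotation is divided into steps of angle at most $\delta$, where $\delta>0$ is small and independent of $L$.

This gives a polynomially long sequence $\psi_0,\psi_1,\dots$, the \emph{sweep} of $\psi$. If $\psi$ is $(\xi-1)$-local, all $\psi_a$ are $\xi$-local; if $\psi$ is invariant, so are they.

Suppose that $\psi$ is invariant and that its sweep belongs to $\mathcal F$. By Lemma \ref{desc}, consecutive states $\hat\psi_a$ are close, and the first and last ones agree up to a negligible error. Closing the sequence cyclically, we define the \emph{holonomy}
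\[
Z(\psi)=\text{the phase of }\prod_a\langle\hat\psi_a,\hat\psi_{a+1}\rangle .
\]
It does not depend on the phases of the vectors. We will only compare holonomies formed with the same sets $X_i$.

\subsection{The holonomy of a group cohomology state}

Let $\G$ act on the spins through a homomorphism $\G\to G$ through which $s$ factors. In case (S) this is the identity. In case (F) we take $G=\Z_2$ and $g\mapsto1$. Let $\chi:\Lambda\to G$ send $\lambda$ to the image of $g_\lambda$. It defines a $G$-bundle on $M$, and hence a number $\langle\chi^*\nu,[M]\rangle\in\F_2$.

Consider the registers of \eqref{ghz} together with arbitrary ancillas in an invariant product state $\varphi$, and put $\Omega=|\emptyset\rangle\otimes\varphi$. Let $\psi^+$ be the vector \eqref{ghz} with $\nu=0$, for the simplices in the layer, tensored with $\varphi$. It is invariant. For a configuration $\gamma$ let $\sS^\gamma$ be the on-site unitary that multiplies $|b_{v_0},\dots,b_{v_d}\rangle$ by $(-1)^{\nu_\Delta(\gamma,b)}$ and fixes $|\emptyset\rangle$. We let it act in this way on every layer, so that it commutes with the sweep. Away from the boundary of the layer, $\sS^0\psi^+$ has the marginals of $\tilde\omega_\nu\otimes\varphi$.

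\begin{prop}\label{eval}
Let $\psi$ be an invariant state of the layer that agrees with $\sS^0\psi^+$, up to a negligible error, on the horizontal projection of $(LP)^{+L}$. Suppose $\mathcal F$ contains the sweeps of $\psi$, $\psi^+$ and $\sS^0\psi^+$. Then
\[
Z(\psi)\approx(-1)^{\langle\chi^*\nu,[M]\rangle}Z(\psi^+).
\]
\end{prop}

\begin{proof}
For each vertex $w$ of $P$, extend $\chi$ to a homomorphism $\beta_w:E\to G$ that vanishes on $e_i$ for all facets $i$ containing $w$. This is possible because $\Lambda$ acts freely. Label each point $z\in\R^n$ by a vertex $w(z)$ of $P$ that lies on all facets with $\phi_i(z)\ge-5\eta L$.

\emph{Step 1: a global sign operator.} When the occupied layer is at height $k$, or on its way to $k+1$, put
\[
\beta(v,e)=\beta_{w(v,k)}(e)
\]
for vertices $v$ of $K$. Apply $\sS^{\beta(\cdot,e)}$ on the sheet $e$. The map $\iota_\lambda$ adds $\chi(\lambda)$ to the spins and shifts the sheet by $\lambda$. Also $\beta(v,e+\lambda)=\beta(v,e)+\chi(\lambda)$, and $\nu$ is homogeneous. So these operators define an on-site unitary $\hat\sS^\beta$ of the quotient system. We claim that
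\begin{equation}\label{sign}
\hat\psi_a\approx\hat\sS^\beta\hat\psi^+_a\qquad\text{up to a phase.}
\end{equation}

By Lemma \ref{glue}(ii) it is enough to compare marginals on a ball $O$ of radius $\kappa L$ that meets $X$. Sites in the state $\Omega_x$ remain so under doubling, by (D2), and $\sS$ fixes them. So we may assume that $O$ meets the occupied layers. Put $J=J(O)$. The labels of the vertices near $O$ lie on all facets in $J$. Hence $\beta(v,\cdot)$ is constant on each coset of $E_J$ for these $v$.

Fix a coset. Let $\gamma$ equal this constant value near $O$, and $0$ elsewhere. By (D3), applying $\sS^\gamma$ on all sheets of the coset amounts to replacing $\psi_a^+$ by $\sS^\gamma\psi^+_a$ before doubling. Repeated use of \eqref{prism} gives $\sS^\gamma\psi_a^+=\pm\sS^0\psi^+_a$. So the right side of \eqref{sign} has marginal $\approx\sigma_O(\sS^0\psi_a^+)\approx\sigma_O(\psi_a)$. This proves \eqref{sign}. The same proof works if each vertex $v$ carries either of the labels $w(v,k)$ and $w(v,k+1)$.

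\emph{Step 2: changing the labels.} While $\beta$ is fixed, the vectors on the right of \eqref{sign} have the same overlaps as the $\hat\psi_a^+$. At the two ends of the sweep $\hat\sS^\beta$ acts trivially. Each time the layer reaches a new height, we update the labels one vertex at a time, in order of decreasing colour. Consider one update $\beta\to\beta'$ at a vertex $v$, and put
\[
c_e=\sum_{\Delta\ni v}\nu_\Delta\big(\beta(\cdot,e),\beta'(\cdot,e)\big).
\]
This depends only on $e+\Lambda$. We claim that
\begin{equation}\label{jump}
\hat\sS^{\beta'}\hat\psi_a^+\approx(-1)^{\sum_{e\in E/\Lambda}c_e}\,\hat\sS^\beta\hat\psi_a^+ .
\end{equation}

Let $O$ be the ball of radius $\kappa L$ about the current position of $v$, and put $J=J(O)$. We compute the expectation of $\hat\sS^\beta\hat\sS^{\beta'}$ in $\sigma_O(\psi_a^+)$. On the sheet $e$ this operator is an on-site unitary $T_e$ supported on the registers of the simplices containing $v$. By \eqref{prism}, $T_e\psi_a^+=(-1)^{c_e}\psi_a^+$.

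If $J=\emptyset$, every sheet carries $\psi_a^+$ or its conjugate, and the expectation is the stated sign. If $J\neq\emptyset$, then $T_e$ and $c_e$ are constant on cosets of $E_J$, so $\sum_e c_e=0$. Since $T_e$ preserves the state $\psi_a^+$, (D3) shows that its copies fix the doubled vectors exactly. So the expectation is $1$. If $v$ is near the boundary of the layer, no site of $X$ is involved and $J\ne\emptyset$, so both signs are again $1$. This proves \eqref{jump}.

\emph{Step 3: adding up the signs.} For vertices $w_0,\dots,w_n$ of $P$ put
\[
c(w_0,\dots,w_n)=\sum_{e\in E/\Lambda}\nu\big(\beta_{w_0}(e),\dots,\beta_{w_n}(e)\big).
\]
The simplices that occur in the updates are exactly those of the staircase triangulation of $K\times\R$. So Steps 1 and 2 show that $Z(\psi)/Z(\psi^+)\approx(-1)^\Sigma$, where $\Sigma$ is the sum of $c$ over these simplices, evaluated on the labels of their vertices.

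The function $c$ is a cocycle. It vanishes if all $w_k$ lie on one facet $i$, since the terms for $e$ and $e+e_i$ then cancel. Therefore $c\circ w$ is a cocycle on the singular simplices of diameter less than $\eta L$, and it vanishes on those not contained in the interior of $LP$. Its value $\Sigma$ on the fundamental class may thus be computed with any fine triangulation.

Take a fine triangulation of $LP$. Its reflected copies triangulate $\mathcal Z$. The map $(z,e)\mapsto\beta_{w(z)}(e)$ is well defined on the vertices of that triangulation and is $\chi$-equivariant. It therefore classifies the $G$-bundle on $M$, and $\Sigma=\langle\chi^*\nu,[M]\rangle$.
\end{proof}

\section{Stability}\label{stab}

For four pure states that form a square, the \emph{Bargmann product} is the product of the four overlaps taken around the square.

\begin{prop}\label{flat}
Let $\psi$ be obtained from $\Omega$ by a symmetric interaction restricted to the layer, and let $\delta$ be small enough. There is a polynomially large set $\mathcal F_0$ of $\xi$-local states such that $Z(\psi)\approx1$ whenever $\mathcal F\supset\mathcal F_0$.
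\end{prop}

\begin{proof}
Group the terms of the interaction by their lexicographically first site. Switch the groups on one after another, each in increments so small that the evolved vector moves by at most $\delta$. This gives polynomially many invariant states, running from $\Omega$ to $\psi$. Let $\psi_{a,u}$ be the $a$th state in the sweep of the $u$th one, and let $\mathcal F_0$ be the set of all $\psi_{a,u}$. They are $\xi$-local by Lemma \ref{LR}(i).

On three sides of this grid, namely $u=0$ and the two extreme values of $a$, the state is $\Omega$ on $(LP)^{+L}$. By Lemma \ref{desc}(ii) the states $\hat\psi_{a,u}$ are constant there, up to negligible errors. The fourth side gives $Z(\psi)$. So it suffices to show that the Bargmann product of each elementary square has negligible phase.

Fix a square with corners $\psi^{00},\psi^{10},\psi^{11},\psi^{01}$. By Lemma \ref{LR}(ii) there are points $z_1,z_2$ such that changing the $k$th index changes the state only in $z_k^{+2\xi}$, up to negligible errors. By Lemma \ref{desc}(iii) the four quotient states are close to one another when $\delta$ is small. In particular they have the same parity, and their Bargmann product $\mathcal B$ is close to $1$.

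\emph{Case 1: $|z_1-z_2|>10\kappa L$.} By Lemma \ref{desc}(ii) and Uhlmann's theorem, there are even unitaries $T_k$ supported in $z_k^{+3\kappa L}$ with $\hat\psi^{10}\approx T_1\hat\psi^{00}$ and $\hat\psi^{01}\approx T_2\hat\psi^{00}$. Every ball of radius $\kappa L$ misses one of the two supports. On a ball that misses the second, $T_1T_2\hat\psi^{00}$ agrees with $\hat\psi^{10}$, and hence with $\hat\psi^{11}$. The other case is symmetric. By Lemma \ref{glue}(ii), $T_1T_2\hat\psi^{00}\approx\hat\psi^{11}$ up to a phase. Since $T_1$ and $T_2$ commute,
\[
\mathcal B\approx|\hat\psi^{00}(T_1)|^2\,|\hat\psi^{00}(T_2)|^2>0 .
\]

\emph{Case 2: $|z_1-z_2|\le10\kappa L$.} For each corner $c$ there is an even unitary $T_c$ supported in $z_1^{+13\kappa L}$ with $\hat\psi^c\approx T_c\hat\psi^{00}$. Let $O=z_1^{+20\kappa L}$. Place $T_c$ on the sheets $E'$ chosen for $O$, and put
\[
\tilde T_c=\prod_{\lambda\in\Lambda}\iota_\lambda(T_c).
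\]
The states $\tilde T_c\DD\psi^{00}$ and $\DD\psi^c$ agree on $O$ by Lemma \ref{desc}(i). They agree outside $z_1^{+13\kappa L}$ by Lemma \ref{desc}(ii). Hence they agree everywhere, by Lemma \ref{glue}(ii) on the doubled system. Using Lemma \ref{desc}(i) again, and the linearity of $\iota_\lambda$,
\[
(\DD\psi^{00})(\tilde T_c^*\tilde T_{c'})\approx\hat\psi^{00}(T_c^*T_{c'})^{|\Lambda|}.
\]
So $\mathcal B^{|\Lambda|}$ equals the Bargmann product of the four states $\DD\psi^c$, up to a negligible error. These states are canonical purifications across the same set $X_m$, so their overlaps are nonnegative by (D1). Thus $\mathcal B^{|\Lambda|}$ has negligible phase. Since $\mathcal B$ is close to $1$, so has $\mathcal B$.
\end{proof}

\begin{thm}\label{obstruction}
If $\omega_\nu$ is trivial for the symmetry $\G$, then $\langle\chi^*\nu,[M]\rangle=0$ for every structure of type (S) or (F).
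\end{thm}

\begin{proof}
By Lemmas \ref{prod} and \ref{stack} there is an invariant product state $\varphi$ with the following property. Both $\tilde\omega_\nu\otimes\varphi$ and $\tilde\omega_0\otimes\varphi$ are obtained from $\Omega=|\emptyset\rangle\otimes\varphi$ by symmetric locally generated automorphisms. Restrict the two interactions to the layer, and call the resulting states $\psi$ and $\psi'$.

Let $\mathcal F$ contain the two sets given by Proposition \ref{flat} and the sweeps of $\psi^+$ and $\sS^0\psi^+$. Then $Z(\psi)\approx Z(\psi')\approx1$. By Lemmas \ref{LR}(iii) and \ref{desc}(ii), $Z(\psi^+)\approx Z(\psi')$. Proposition \ref{eval} now gives $(-1)^{\langle\chi^*\nu,[M]\rangle}\approx1$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmspin}]
If $\omega_\nu\sim\omega_{\nu'}$, then Lemma \ref{stack} gives $\omega_{\nu+\nu'}\sim\omega_{\nu'}\otimes\omega_{\nu'}\sim\omega_0$, and $\omega_0$ is a product state. By Theorem \ref{obstruction}, $\nu+\nu'$ vanishes on all structures of type (S). By Lemma \ref{tower}, $[(-1)^{\nu+\nu'}]=0$.
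\end{proof}

\begin{proof}[Proof of Corollary \ref{corspin}]
Let $\varpi$ be a homogeneous cocycle representing the class. The state has spins in $\G$ and wave function $\prod_\Delta\varpi(1,b_{v_0},\dots,b_{v_d})^{\pm1}$, the sign being the orientation of $\Delta$. The corresponding diagonal automorphism is symmetric and has finite range.

Keep only the symmetry under the subgroup $G$. Rotate each spin from the uniform superposition over $\G$ to that over $G$, and conjugate this rotation by the diagonal automorphism. Since $\ell^2(\G)\cong\ell^2(G)\otimes\ell^2(G\backslash\G)$, we arrive at the state of $\varpi|_G$, stacked with a product state.

Write $\varpi|_G$ as $(-1)^\nu$ times the coboundary of $e^{i\mu}$, with $\mu$ a real equivariant cochain. The coboundary contributes $\prod_\Delta e^{\pm i\mu(b_{v_0},\dots,b_{v_d})}$, because its other terms cancel between neighbouring simplices. This factor is generated by a symmetric interaction. So the state is in the phase of $\omega_\nu$, and Theorem \ref{thmspin} applies.
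\end{proof}

\section{Dirac states}\label{dirac}

The real Clifford algebra with $d$ generators of square $+1$ and $d+3$ of square $-1$ is $\mathrm M_{2^d}(\mathbb H)\oplus\mathrm M_{2^d}(\mathbb H)$. Let $W_*$ be an irreducible orthogonal module. It has real dimension $2^{d+2}$, and the action commutes with $\mathbb H$. Write the generators as
\[
\Gamma_1,\dots,\Gamma_d,\qquad i\Gamma_0,\ i\Sigma_0,\dots,i\Sigma_{d+1}.
\]
Then $W_*$ is a Dirac module for each allowed $\F$. On one-particle operators $g$ acts by $H\mapsto tHt^{-1}$ for even $d$ and by $H\mapsto t\bar Ht^{-1}$ for odd $d$. In both cases it fixes $H_{W_*}$ and $\Gamma_0$, and it reverses every $\Sigma_c$.

In this section $G=\Z_2$ and
\[
\nu(b_{-1},b_0,\dots,b_d)=\prod_{k=0}^d(b_{k-1}+b_k).
\]
This cocycle represents the $(d+1)$st power of the generator of $H^1(\Z_2,\F_2)$. The element $g$ flips the spins, while $\Theta$ and the unit scalars act trivially on them.

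\begin{prop}\label{mass}
If the spacing $R$ of $K$ is large enough, then $\omega_{W_*}\sim\omega_\nu$.
\end{prop}

\begin{proof}
\emph{Step 1: a path for each spin configuration.} Add the spins in the state $|+\rangle$. Let $f_v$ be the barycentric coordinate functions of $K$, and let $\mathbf e_0,\dots,\mathbf e_{d+1}$ be the standard basis of $\R^{d+2}$. For a configuration $b$ let $\mathbf n_b(x)\in S^d$ be the normalization of
\[
\sum_vf_v(x)(-1)^{b_v}\mathbf e_{\mathrm{colour}(v)} .
\]
Its Lipschitz constant is $O(1/R)$. Each simplex is mapped homeomorphically onto the orthant given by its spins. Counting the simplices with spins $(1,0,1,\dots)$ shows that, on a torus,
\begin{equation}\label{deg}
\deg\mathbf n_b\equiv F_\nu(b)\pmod2 .
\end{equation}

For $u\in[0,1]$ and $|\theta|\le\pi/2$ put $H_u=(1-u)H_{W_*}+u\Gamma_0$ and
\[
H(u,\theta,b)=H_u+u(1-u)\,(\cos\theta\,\mathbf n_b+\sin\theta\,\mathbf e_{d+1})\cdot\Sigma .
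\]
Its square is $H_u^2+u^2(1-u)^2+O(1/R)$, and $H_u$ is invertible near $u=0$ and $u=1$. So these operators have a uniform gap when $R$ is large. Let $p(u,\theta,b)$ be the positive spectral projection. The symmetry $g$ sends $p(u,\theta,b)$ to $p(u,-\theta,\bar b)$, where $\bar b$ is the flipped configuration.

By the Combes--Thomas estimate and the resolvent identity, the kernels of $p$ and its derivatives decay exponentially. Their entries near $x$ change by $O(e^{-cr})$ if the operator is changed outside $x^{+r}$. The constants do not depend on $R$ or on the volume.

\emph{Step 2: the controlled evolution.} Put $\mathcal K(u,b)=i[\partial_up,p]$ at $\theta=0$. This operator is imaginary and self-adjoint, and $\partial_up=-i[\mathcal K,p]$. Its second quantization is $\frac12\sum\mathcal K_{ab}B_aB_b$, where the $B_a$ correspond to a real orthonormal basis of on-site vectors. Insert the spin operators for $b$. The result is a symmetric interaction with exponential decay. Indeed, we can localize each coefficient by averaging over distant spins and telescoping, and this respects the symmetry.

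We run this evolution on a torus of side $N_1R$, with $N_1$ even. For each $b$ it carries the ground state of $H_{W_*}$ to that of $\Gamma_0$, which is an invariant product state independent of $b$. The final state is therefore this product state stacked with a spin state, whose wave function is a phase $e^{i\ph(b)}$.

\emph{Step 3: the phase.} Since $\mathcal K$ is off-diagonal with respect to $p$, the generator has zero expectation in the ground state. So the evolution is parallel transport for the Berry connection. For quasi-free ground states the curvature of this connection is $\pm\frac i2\operatorname{Tr}p[\partial_up,\partial_\theta p]$. With the appropriate sign, put
\[
\mathcal C_x(\theta,b)=\pm\frac i2\int_0^1\tr_x\big(p[\partial_up,\partial_\theta p]\big)\,du,
\]
where $\tr_x$ is the trace over the site $x$. Put also
\[
\ph^+_x(b)=-\int_0^{\pi/2}\mathcal C_x\,d\theta,\qquad\ph_x^-(b)=\int_{-\pi/2}^0\mathcal C_x\,d\theta .
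\]
At $\theta=\pm\pi/2$ the path does not depend on $b$. By Stokes' theorem, $\ph(b)=\mathrm{const}+\sum_x\ph_x^+(b)$ modulo $2\pi$.

The action of $g$ gives $\ph_x^\pm(\bar b)=(-1)^{s(g)}\ph_x^\mp(b)$. Hence the real functions $\frac12(\ph_x^++\ph_x^-)$ define a symmetric diagonal interaction with exponential decay. Evolving by it, we remove their sum from the phase. What remains is
\[
\mathrm{const}-\tfrac12\Phi(b),\qquad\Phi(b)=\sum_x\int_{-\pi/2}^{\pi/2}\mathcal C_x\,d\theta .
\]
By Lemma \ref{index} below and \eqref{deg}, the wave function is now $(-1)^{F_\nu(b)}$ up to a constant.

Finally let $N_1\to\infty$. Both interactions converge locally with uniform decay, so their evolutions converge by Lieb--Robinson bounds. The initial and final states converge as well. This proves the proposition.
\end{proof}

\begin{lem}\label{index}
For large $R$, all even $N_1\ge8$ and all $b,b'$,
\[
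\Phi(b)-\Phi(b')\equiv2\pi(\deg\mathbf n_b-\deg\mathbf n_{b'})\pmod{4\pi}.
\]
\end{lem}

\begin{proof}
The families for $b$ and $b'$ coincide on the boundary of the parameter square. Glue the two squares to a sphere $S$. Then $\Phi(b)-\Phi(b')=\pm\pi c_1$, where $c_1$ is the Chern number of the range of $p$ over $S$. We must show that $c_1\equiv2(\deg\mathbf n_b-\deg\mathbf n_{b'})\bmod4$.

First let $N_1=8$, so that there are finitely many $b,b'$. As $R\to\infty$, the position unitaries and the translations commute asymptotically. They define a $*$-homomorphism from $C(\mathbb T^{2d})$ to bounded sequences of matrices modulo null sequences. Tensoring with $C(S)$ and lifting projections gives a homomorphism
\[
K^0(\mathbb T^{2d}\times S)\longrightarrow\prod_RK^0(S)\Big/\bigoplus_RK^0(S).
\]
It sends the class of the positive spectral projection of the symbol of $H$ to the class of $p$. It is multiplicative on external products. By \cite{EL}, the clock and shift matrices send the Bott class of $\mathbb T^2$ to $\pm1$. So the top class of $\mathbb T^{2d}\times S$ is sent to the Bott class of $S$, up to sign.

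The symbol is a nonvanishing linear combination of $2d+3$ anticommuting involutions on a space of dimension $2^{d+2}$. Their product is a scalar, since $W_*$ is irreducible. They therefore form two copies of one irreducible complex Clifford module. So, up to a trivial bundle, the symbol class is twice the pullback of the Bott class under a map $\mathbb T^{2d}\times S\to S^{2d+2}$.

The symbol of $H_u$ vanishes only at $(k,u)=(0,\frac12)$, and it does so nondegenerately. Counting preimages of a point in the span of the $\Sigma_c$ shows that this map has degree $\pm(\deg\mathbf n_b-\deg\mathbf n_{b'})$. By Hopf's theorem the pullback is that multiple of the top class. This proves the claim for $N_1=8$ and large $R$.

For general $N_1$ it suffices to flip one spin, at a vertex $v$. Compare with the same flip on the torus with $N_1=8$, in a configuration that agrees with $b$ on $v^{+3R}$. The two changes of degree are equal. By the locality estimates in Step 1, the two changes of $\Phi$ differ by $O(R^de^{-cR})$, uniformly in $N_1$ and $b$. Both lie in $\pi\Z$, so they are equal for large $R$.
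\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdirac}]
Dirac modules are modules over the real Clifford algebra of signature $(d,1)$, tensored with $\F$. This algebra is simple unless $d\equiv2\bmod4$. In that case it has two irreducible modules of equal dimension, distinguished by $t=\pm1$, and $\tr t=0$ forces equal multiplicities. So every Dirac module is a multiple of one minimal module $W_1$. In particular $W_*$ consists of $k_*$ copies of $W_1$, where $k_*=2^{d+2}/\dim_\R W_1$ is a power of $2$.

By Proposition \ref{mass} and Lemma \ref{stack}, $\omega_{W_*}\otimes\omega_{W_*}\sim\omega_0$ is trivial. So the phases of the Dirac states form a cyclic group whose order divides $2k_*$.

If the order were smaller, then $\omega_{W_*}$, and hence $\omega_\nu$, would be trivial. It would remain trivial for the subgroup $\langle g,\Theta\rangle$. For the structure (F), however, $\langle\chi^*\nu,[\R P^{d+1}]\rangle=1$. This contradicts Theorem \ref{obstruction}. The order is therefore $2k_*=2^{d+3}/\dim_\R W_1$.
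\end{proof}

\appendix
\section{Basic notations}\label{appA}

Distances are taken in the supremum norm. The closed $r$-neighbourhood of a set $S$ is $S^{+r}$, and a \emph{ball} is a set $z^{+r}$. A subset of $\R^n$ also stands for the sites it contains, including all their copies. The marginal of $\psi$ on $\A_X$ is $\psi_X$. We identify pure states with homogeneous unit vectors, and $\|\cdot\|$ on states is the trace norm. A union of disjoint sets of sites is written $AB$.

The mutual information is $I(A:B)$, and $I(A:C|B)=I(A:BC)-I(A:B)$. For even states of graded systems these have their usual properties \cite{AM}. Being a relative entropy, $I(A:B)$ decreases under restriction to a graded matrix subalgebra of $\A_B$. Thus $I(A:C|B)\ge0$ and, by the chain rule, $I(A:C|BA')\le I(AA':C|B)$. By Fannes' inequality, a negligible change of the state changes these quantities negligibly.

We use Uhlmann's theorem in the following form. Suppose two vectors of the same parity have marginals outside $Y$ at distance $\varepsilon$. Then an even unitary in $\A_Y$ maps the first to within $\sqrt\varepsilon$ of the second. It can be taken even because it comes from the polar decomposition of the even operator $\operatorname{Tr}_{Y^c}|\psi'\rangle\langle\psi|$.

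\section{Canonical purification of graded systems}\label{appB}

Let $\A$ be a finite system with tracial state $\tau$, and let $\mathsf E_Y$ be the $\tau$-preserving conditional expectation onto $\A_Y$. We have $\mathsf E_Y\mathsf E_{Y'}=\mathsf E_{Y\cap Y'}$ \cite{AM}. If $\rho$ is the density of a state $\psi$ with respect to $\tau$, put $\rho_Y=\mathsf E_Y\rho$.

The algebra acts by left multiplication on $L^2(\A,\tau)$. Define an antiunitary involution by $\mathbf ja=(-i)^{|a|}a^*$ for homogeneous $a$, and put $j=\mathrm{Ad}\,\mathbf j$. The algebras $\A$ and $j(\A)$ graded-commute and generate all operators. The \emph{canonical purification} $D_X\psi$ is the vector state of $\rho_X^{1/2}$ on $\A_X\otimes j(\A_X)$. Explicitly,
\[
(D_X\psi)(a\,j(b))=(-i)^{|b|}\,\tau\big(\rho_X^{1/2}a\rho_X^{1/2}b^*\big).
\]
It has the following properties.
\begin{enumerate}
\item[(D1)] $D_X\psi$ is pure. Two such vectors have nonnegative overlap. By the Powers--St\o rmer inequality, the square of their distance is at most $\|\psi_X-\psi'_X\|$.
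\item[(D2)] $D_X(\psi\otimes\psi')=D_X\psi\otimes D_X\psi'$. This follows from the formula: for odd factors, the sign from reordering is compensated by $(-i)^2$. In particular the vector $1$ is a product state, and outside $X$ the vector $\rho_X^{1/2}$ coincides with it. If $\psi_X$ is pure, then $D_X\psi$ is the product of $\psi_X$ and its conjugate.
\item[(D3)] If $T$ is a product of even on-site unitaries and $T_X$ is its part in $X$, then $D_X(T\psi)=T_X\,j(T_X)\,D_X\psi$ as vectors. In particular $T_Xj(T_X)$ fixes the vector $D_X\psi$ if $T$ preserves the state $\psi$.
\item[(D4)] The state $D_X\psi$ is invariant under $j$. An even on-site automorphism $g$, linear or antilinear, acts on $L^2(\A,\tau)$ by $a\mapsto g(a)$. This extends $g$ to the doubled system, compatibly with composition. The extension preserves $D_X\psi$ if $g$ preserves $\psi$. It commutes with $j$ if $g$ is linear, and satisfies $jg=\Theta gj$ if $g$ is antilinear.
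\end{enumerate}

The next lemma uses Petz's recovery isometry and the interpolation method of \cite{JRSWW}. We include a proof because we need the conclusion for the vectors $\rho^{1/2}$ themselves.

\begin{lem}\label{petz}
Let $A,B,C$ be disjoint, and let $\mathsf d$ be the dimension of their joint Hilbert space. There is an even unitary $T\in\A_{BC}\otimes j(\A_C)$ with
\[
\|T\rho_{AB}^{1/2}-\rho_{ABC}^{1/2}\|_2^4\le C_0(1+\log\mathsf d)\,I(A:C|B),
\]
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
By compactness we may assume that $\rho=\rho_{ABC}$ is invertible. Put $k=\rho_{BC}^{1/2}\rho_B^{-1/2}$, so that $\mathsf E_{C^c}(k^*k)=\mathsf E_B(k^*k)=1$. Let $\Pi$ be the projection onto $L^2(\A_{C^c})$. It is the support projection of the product vector $1$ on $\A_C\otimes j(\A_C)$. Then $k\Pi$ is an even partial isometry with initial projection $\Pi$. Extend it to an even unitary $T$ of the finite-dimensional algebra $\A_{BC}\otimes j(\A_C)$. We have $T\rho_{AB}^{1/2}=k\rho_{AB}^{1/2}$.

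On the strip $0\le\operatorname{Re}z\le\frac12$ consider the bounded analytic function
\[
f(z)=\tau\big(\rho_{BC}^z\rho_B^{-z}\rho_{AB}^z\rho^{1-z}\big).
\]
On both boundary lines $|f|\le1$; on the right one this uses the fact that $k$ is isometric on $L^2(\A_{AB})$. So $y=1-\operatorname{Re}f$ is a bounded nonnegative harmonic function. We have $y(0)=0$ and $f'(0)=-I(A:C|B)$. Differentiating the Poisson formula at $0$ and dropping the contribution of the left line gives
\[
I(A:C|B)\ge\int_\R\frac{2\pi}{1+\cosh2\pi r}\;y(\tfrac12+ir)\,dr .
\]

The $r$-derivative of $f(\frac12+ir)$ is a sum of four terms. By Cauchy--Schwarz and the isometry property, they are bounded by $\tau(\rho_Y\log^2\rho_Y)^{1/2}$ for $Y=BC,B,AB,ABC$. Each of these is at most $1+\log\mathsf d$. So $y(\frac12+ir)\ge y(\frac12)-4(1+\log\mathsf d)|r|$. Inserting this in the integral gives
\[
y(\tfrac12)^2\le C_1(1+\log\mathsf d)\,I(A:C|B).
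\]
Finally, $\|k\rho_{AB}^{1/2}-\rho^{1/2}\|_2^2=2y(\frac12)$.
\end{proof}

\section{Miscellaneous lemma}

\begin{lem}\label{tower}
Let $G=\Z_2^k$, let $n\ge1$, and let $\nu\in H^n(G,\F_2)$ have nonzero image in $H^n(G,\Uo_s)$. Then $\langle\chi^*\nu,[M]\rangle=1$ for some structure of type (S).
\end{lem}

\begin{proof}
Write $H^*(G,\F_2)=\F_2[y_1,\dots,y_k]$, with coordinates chosen so that $s=0$ or $s=y_1$. The operator $\partial=\mathrm{Sq}^1+s$ is the Bockstein of the twisted module $\Z_4\subset\Uo_s$. Its image vanishes in $H^n(G,\Uo_s)$, so $\nu\notin\operatorname{im}\partial$. For a structure of type (S) we have $w_1(M)=\chi^*s$, so by Wu's formula $\operatorname{im}\partial$ vanishes on $[M]$. We may therefore change $\nu$ by elements of $\operatorname{im}\partial$. We argue by induction on $k$; for $k=0$ there is nothing to prove.

If $k=1$ and $s=y_1$, the odd powers of $y_1$ lie in $\operatorname{im}\partial$. So $n$ is even and $\nu=y_1^n$, and we take $M=\R P^n$.

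Otherwise $s$ does not involve $y=y_k$. For even $r\ge2$ and a polynomial $z$ in the other variables,
\[
\partial(y^{r-1}z)=y^rz+y^{r-1}\partial z .
\]
So we may assume that $\nu$ contains no positive even power of $y$. If it does not contain $y$ at all, we use the induction hypothesis.

In the remaining case choose a monomial $y_1^{n_1}\cdots y_{k-1}^{n_{k-1}}y^r$ of $\nu$ with $r$ maximal; then $r$ is odd. Let $\mathcal Z=S^r\times\prod_aS^{n_a}$, omitting the indices with $n_a=0$. Let $\lambda_k$ be the antipodal map of $S^r$. Let $\lambda_a$ be the antipodal map of $S^{n_a}$, composed with the reflection of one coordinate of $S^r$ if that is needed to make $|\lambda_a|$ congruent modulo $2$ to the coefficient of $y_a$ in $s$.

These maps generate a group $\Lambda$ that acts freely. Let $\chi$ send them to the basis vectors dual to the corresponding $y_a$. Since $|\lambda_k|=r+1$ is even, this is a structure of type (S). The manifold $M$ is an $\R P^r$-bundle over $\prod_a\R P^{n_a}$, and $y$ restricts to the generator on the fibre. The chosen monomial evaluates to $1$. In every other monomial of $\nu$, the factor pulled back from the base vanishes.
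\end{proof}

\end{document}
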